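\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb,hyperref}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem*{rmks}{Remarks}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\bp}{\boldsymbol{\psi}}
\newcommand{\bc}{\boldsymbol{\chi}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}

\begin{document}

\title{Sharp asymptotics of the Lyapunov exponent for the standard map at all energies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For the Schr\"odinger operator generated by the standard map with large coupling $\lambda$, we prove that the Lyapunov exponent equals $\ln(\lambda/2)+O(\lambda^{-2}\ln^C\lambda)$ at every energy in the bulk of the spectrum, and we give the corresponding formula at all other real energies. No energy and no large $\lambda$ is excluded, and the power of $\lambda$ is optimal. In particular, Chirikov's formula for the metric entropy holds with this error. We also show that one ergodic component fills all but $O(\lambda^{-2}\ln^C\lambda)$ of the torus.
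\end{abstract}

\section{Introduction}

\subsection{Standard map}

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$. The standard map with coupling $\lambda$ is the diffeomorphism
\[ T(x_{-1},x_0)=(x_0,\ 2x_0+\lambda\sin x_0-x_{-1}) \]
of $\mathbb T^2$. It preserves the normalized area $\PP$. Writing $T^j\omega=(x_{j-1},x_j)$, we attach to each initial point $\omega$ the operator
\[ (H_\omega\psi)_j=\lambda^{-1}(\psi_{j-1}+\psi_{j+1})-(\cos x_j)\,\psi_j . \]
Let $\gamma(E;\omega)$ be the Lyapunov exponent of the equation $H_\omega\psi=E\psi$, and let $\gamma(E)$ be its mean over $\omega$. At $E_*=2/\lambda$ this equation is the linearization of $T$, so Pesin's formula \cite{P} identifies $\gamma(E_*)$ with the metric entropy $h(T)$.

If each site simply multiplied a solution by $\lambda(\cos x_j+E)$, the mean exponent would be
\[ \gamma_0(E)=\int_0^{2\pi}\ln|\lambda(\cos x+E)|\,\frac{dx}{2\pi}
=\ln\frac\lambda2+\operatorname{arccosh}\max(1,|E|). \]
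For the entropy this is Chirikov's prediction \cite{Ch}. Our main result is that it is accurate at every energy.

\begin{thm}\label{t:1}
There are absolute constants $C$ and $\lambda_0$ such that, for all $\lambda\ge\lambda_0$ and all $E\in\mathbb R$,
\begin{equation}\label{e:main}
|\gamma(E)-\gamma_0(E)|\le\frac{\ln^C\lambda}{\lambda+\lambda^2|E^2-1|}.
\end{equation}
In particular,
\[ h(T)=\ln(\lambda/2)+O(\lambda^{-2}\ln^C\lambda). \]
The powers of $\lambda$ in \eqref{e:main} cannot be improved. Namely,
\begin{equation}\label{e:out}
1\le\lambda^2(E^2-1)\,(\gamma_0(E)-\gamma(E))\le4\qquad\text{for }|E|\ge1+2/\lambda,
\end{equation}
and, in the sense of distributions on $(-1,1)$,
\begin{equation}\label{e:in}
\lambda^2(\gamma(E)-\gamma_0(E))\longrightarrow\frac1{1-E^2}\qquad(\lambda\to\infty).
\end{equation}
\end{thm}

\begin{rmks}\hfill
\begin{enumerate}
\item For each $\epsilon>0$ and all large $\lambda$, the set $\{E:\gamma(E)<(1-\epsilon)\ln\lambda\}$ is empty.
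\item The limit \eqref{e:in} agrees with the correction $(\lambda^2-4)^{-1}$ to Chirikov's formula, found heuristically and numerically in \cite{TL}. We do not determine this term at the individual energy $E_*$, nor the correct power of the logarithm in \eqref{e:main}.
\item Two steps use compactness, so $\lambda_0$ is not explicit.
\end{enumerate}
\end{rmks}

Shamis and Spencer \cite{SS}, improving on \cite{Sp}, bounded the measure of the set in the first remark, within $[-1/2,1/2]$, by $C\exp(-c\lambda^\beta)$ for every $\beta<4/3$. For most $\lambda$ they obtained every $\beta<2$ near a given energy. Bourgain \cite{B} showed that $\gamma(E)>0$ for almost every $E$. Exponents of order $\ln\lambda$ for small random perturbations of $T$ were obtained in \cite{BXY}.

The energy $E_*$ was reached only recently. A preprint of OpenAI \cite{O} proves that $h(T)>0$ for all large $\lambda$. Building on it, Slijep\v{c}evi\'c \cite{Sl} proved that $\ln(\lambda+4)-2^{430}\le h(T)\le\ln(\lambda+4)$ for large $\lambda$. These theorems concern $E_*$ alone.

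Our proof follows the framework of \cite{O}. From that paper we take the shortfall from maximal growth, the two kinds of estimate in Propositions~\ref{p:glue} and \ref{p:bridge}, their use to exclude intermediate growth rates, and the picture of one slow interval between two fast rays. The plan of the proof of Proposition~\ref{p:glue} (pairing of scales, reciprocal cosines, counting of patterns) is also from \cite{O}. Closing the argument at fixed $\lambda$ by a quadratic inequality is an idea of \cite{Sl}. All these ingredients are proved below in the form we need.

There are three main additions. First, we extend the estimate on cancellations to all energies. The two reciprocal cosines can then cancel identically, and we deal with this by following the orbit one step further. Second, the small parameter in \cite{Sl} is the mean shortfall, which has order $1/\ln\lambda$. We count instead the ends of long slow stretches, and obtain an induction whose small parameter is the probability of a slow block. Third, we show that this probability starts at about $\lambda^{-2}$ in the bulk.

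\subsection{The chaotic sea}

Our second result describes the orbits that carry the entropy.

\begin{thm}\label{t:2}
For $\lambda\ge\lambda_0$ there is an invariant set $\Omega\subset\mathbb T^2$ with
\[ \PP(\Omega)\ge1-\lambda^{-2}\ln^C\lambda \]
on which $T$ is ergodic, and in fact Bernoulli. At almost every point of $\Omega$ the Lyapunov exponent of $T$ is $\ln(\lambda/2)+O(\lambda^{-2}\ln^C\lambda)$.
\end{thm}

A hyperbolic ergodic component of positive area is obtained in \cite{O}. In \cite{Sl} the set with zero exponent is shown to have area $O(1/\ln\lambda)$. One cannot have $\PP(\Omega)=1$ for all large $\lambda$, because of elliptic islands \cite{Ch,D}.

\section{Preliminaries}

Throughout, $\lambda$ is large, $C$ and $c$ denote positive absolute constants, and $\EE$ is the mean over $\omega$. The sequence $(x_j)$ is stationary, and two consecutive terms are independent and uniform. The reflected sequence $\tilde x_j=x_{-1-j}$ is again an orbit.

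For a sequence $\psi$ write $\bp_j=(\psi_{j-1},\psi_j)$. The equation $H_\omega\psi=E\psi$ reads
\[ \bp_{j+1}=A_j\bp_j,\qquad A_j=\begin{pmatrix}0&1\\-1&v_j\end{pmatrix},\qquad v_j=\lambda(\cos x_j+E). \]
For $a\le b$ put $N(a,b)=N(b,a)=\|A_{b-1}\cdots A_a\|$. By Kingman's theorem, $\gamma(E;\omega)=\lim n^{-1}\ln N(0,n)$ exists almost everywhere and in mean. The Wronskian $[\psi,\chi]=\bp_j\wedge\bc_j$ of two solutions does not depend on $j$, and
\begin{equation}\label{e:wr}
N(a,b)=\max_{\psi,\chi\ne0}\frac{|[\psi,\chi]|}{\|\bp_a\|\,\|\bc_b\|}.
\end{equation}
We need two classical facts: the strong hyperbolicity of the hyperbolic plane \cite{NS}, and Worpitzky's estimate for continued fractions.

\begin{lemma}\label{l:tri}
The function $\varrho(a,b)=N(a,b)/(N(0,a)N(0,b))$ satisfies the triangle inequality.
\end{lemma}
\begin{proof}
Apply the Pl\"ucker identity to four solutions that attain $N(a,d)$ and $N(0,b)$ in \eqref{e:wr}. It gives $N(a,d)N(0,b)\le N(a,b)N(0,d)+N(b,d)N(0,a)$.
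\end{proof}

Let $D(i,j)$ be the tridiagonal determinant with diagonal $v_i,\dots,v_j$ and off-diagonal entries $-1$. Up to sign, the entries of $A_{n-1}\cdots A_0$ are the $D(i,j)$ with $i\in\{0,1\}$ and $j\in\{n-2,n-1\}$.

\begin{lemma}\label{l:wor}
Let $E\in\mathbb C$, and suppose that $|v_{k-1}v_k|\ge4$ for $i<k\le j$. Then $D(i,j)=\prod_{k=i}^jv_k\zeta_k$, where $\zeta_i=1$ and
\[ \zeta_k=1-(v_{k-1}v_k\zeta_{k-1})^{-1},\qquad|\zeta_k-1|\le2/|v_{k-1}v_k|\le1/2 . \]
\end{lemma}
\begin{proof}
Use induction and $D(i,k)=v_kD(i,k-1)-D(i,k-2)$.
\end{proof}

Unless stated otherwise, $E\in[-2,2]$ is now fixed. Put $M=\lceil4\lambda\rceil$. Then $A_j$ and its derivative in $x_j$ have norm at most $M$, even for complex $x_j$ with $|\Im x_j|\le1$. For an interval $I=[a,b]$ with integer endpoints, define the \emph{shortfall} and its density by
\[ s_E(I)=|I|-\log_MN(a,b),\qquad s=s_E+s_{E_*},\qquad X(I)=s(I)/|I|\in[0,2]. \]
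For adjacent intervals $I,I'$, submultiplicativity gives
\begin{equation}\label{e:super}
s_E(I)+s_E(I')\le s_E(I\cup I')\le s_E(I)+2|I'| .
\end{equation}
In particular, $s$ is monotone under inclusion.

The theorems will be deduced from the following three propositions, whose proofs are postponed to Sections~\ref{s:short} and \ref{s:dyn}. Put $K=10^5$.

\begin{prop}\label{p:short}
For every $\epsilon\in(0,1)$ there is $C_\epsilon$ such that, for $\lambda\ge\lambda_0(\epsilon)$ and even $n\ge\ln^2\lambda$,
\begin{gather}
\PP\{X([0,n])>\epsilon\}\le n\theta,\qquad\text{where }\theta=\frac{(\ln\lambda)^{C_\epsilon}}{\lambda+\lambda^2|E^2-1|},\label{e:short1}\\
\EE\ln N(0,n)=(n-2)\gamma_0(E)+\EE\ln(1+v_0^2)+O(n^2\theta).\label{e:short2}
\end{gather}
\end{prop}

\begin{prop}\label{p:glue}
For adjacent intervals $I,I'$ and every $\ell\ge1$,
\[ \PP\{s(I\cup I')>K\max(s(I),s(I'),\ell)\}\le2e^{-\ell}. \]
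\end{prop}

\begin{prop}\label{p:bridge}
Let $L\ge100$ be an integer and let $f,g\ge0$ be bounded Borel functions on $\mathbb T^2$. Let $f^+(\omega)$ and $g^+(\omega)$ be their suprema over the open disc of radius $M^{-L/5}$ about $\omega$. Then
\[ \EE\big[f\cdot(g\circ T^L);\ s_{E_*}([0,L])\le L/K\big]\le\tfrac32\,\EE f^+\,\EE g^+ . \]
\end{prop}

For $I=[0,m]$ or $[-m,0]$, the transfer matrix over $I$ is Lipschitz in $\omega$ with constant $mM^{2m}$, and its norm is at least $1$. Hence
\begin{equation}\label{e:lip}
\text{moving $\omega$ by at most $M^{-16m/5}$ changes $X(I)$ by at most $M^{-m}$.}
\end{equation}

\section{Induction on scales}

Fix the absolute constants
\[ \delta=K^{-20},\qquad r=\lceil\log_2(13K^2/\delta)\rceil,\qquad W=2^{r+1},\qquad\delta_0=\delta K^{-32W}. \]
Take $\theta$ from Proposition~\ref{p:short} with $\epsilon=\delta_0/100$; note that $\lambda^{-3}\le\theta\le\lambda^{-1/2}$. Put
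\[ n_0=2\lceil\ln^2\lambda\rceil,\qquad n_k=2^kn_0,\qquad\theta_1=n_0^2\theta . \]
The intervals $[in_k,(i+1)n_k]$ are the \emph{blocks of level $k$}. An interval is \emph{fast} if $X\le\delta$ on it, and \emph{slow} otherwise. The growth lost in joining two blocks is
\[ \kappa_k^E=s_E([-n_k,n_k])-s_E([-n_k,0])-s_E([0,n_k])\in[0,2n_k], \]
and we put $\kappa_k=\kappa_k^E+\kappa_k^{E_*}$.

\begin{prop}\label{p:msa}
We have $\PP\{[0,n_k]\text{ is slow}\}\le C\theta_1$ for every $k$, and
\[ \sum_{k\ge0}n_k^{-1}\,\EE|\kappa_k^E-\kappa_0^E|\le C\theta_1 . \]
\end{prop}

Let $X_k^-$ and $X_k^+$ be the values of $X$ on $[-n_k,0]$ and $[0,n_k]$, and let $Y_k^\pm=\max(X_k^\pm-\delta_0/4,0)$. Define
\[ \sigma_k=\EE(Y_k^+-Y_k^-)^2,\qquad p_k=\PP\{\min_\pm X_k^\pm\le17\delta,\ \max_\pm X_k^\pm\ge\delta_0/2\}. \]
Let $q_k$ be the probability that the four intervals
\begin{equation}\label{e:four}
[-n_k,0],\quad[0,n_k],\quad[-n_k,n_k],\quad[-2n_k,2n_k]
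\end{equation}
are neither all fast nor all slow. Put $Q_\nu=\theta_1+\sum_{k<\nu}q_k$. The next three lemmas bound these quantities in terms of one another.

\begin{lemma}\label{l:A}
For every $\nu\ge0$,
\begin{gather*}
\PP\{[0,n_\nu]\text{ is slow}\}\le Q_\nu,\qquad\sum_{k<\nu}n_k^{-1}\EE|\kappa_k^E-\kappa_0^E|\le CQ_\nu,\\
\EE X_\nu^+\le\delta_0/50+CQ_\nu,\qquad\sum_{k<\nu}\sigma_k\le CQ_\nu .
\end{gather*}
\end{lemma}

\begin{lemma}\label{l:B}
If $\EE X_k^+\le\delta_0/12$, then $p_k\le C(\sigma_k+e^{-cn_k})$.
\end{lemma}

\begin{lemma}\label{l:C}
For every $\nu\ge0$, $\ Q_{\nu+1}\le C\theta_1+C\sum_{k<\nu}p_k^2$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{p:msa} using the lemmas]
Suppose that $Q_\nu\le\lambda^{-1/3}$. Lemmas~\ref{l:A} and \ref{l:B} give $\sum_{k<\nu}p_k\le CQ_\nu$. Lemma~\ref{l:C} then gives $Q_{\nu+1}\le C_1(\theta_1+Q_\nu^2)$ with an absolute $C_1\ge1$. Since $Q_0=\theta_1=o(\lambda^{-1/3})$, induction yields $Q_\nu\le2C_1\theta_1$ for all $\nu$. Now apply Lemma~\ref{l:A}.
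\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:A}]
By stationarity, the probability that a block is slow grows by at most $q_k$ from level $k$ to level $k+1$. Together with \eqref{e:short1}, this is the first bound.

Let $S_k$ be the event that $[-n_k,n_k]$ is slow, and let $m_k=\EE[X_k^+;X_k^+>\delta]\le2Q_k$. We have
\begin{equation}\label{e:double}
X([-n_k,n_k])=\tfrac12(X_k^-+X_k^+)+\kappa_k/n_{k+1}.
\end{equation}
Integrating over $S_k$ gives $\EE[\kappa_k;S_k]/n_{k+1}\le m_{k+1}-m_k+2q_k$, and the sum of these over $k<\nu$ is at most $4Q_\nu$. Also $\EE[\kappa_0;S_k]/n_k\le2^{2-k}Q_\nu$. So the events $S_k$ contribute at most $CQ_\nu$ to the second sum.

Outside $S_k$, let $i\le k$ be the least index such that none of $S_i,\dots,S_k$ occurs. Then
\[ \varrho(-n_i,n_i)\ge M^{-2\delta n_i},\qquad\varrho(\pm n_l,\pm n_{l+1})\le M^{-(2-6\delta)n_l}\quad(i\le l<k). \]
Since $\varrho(-n_l,n_l)=M^{-\kappa_l^E}$, Lemma~\ref{l:tri} gives $|\kappa_k^E-\kappa_i^E|\le M^{-n_i/2}\le\theta$. If $i\ge1$, then $|\kappa_k^E-\kappa_0^E|\le3n_i$, and the event $S_{i-1}\setminus S_i$ occurs. Therefore
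\[ \EE[|\kappa_k^E-\kappa_0^E|;S_k^c]\le\theta+3\sum_{i=1}^kn_iq_{i-1}. \]
Dividing by $n_k$ and summing completes the second bound. The same proof applies to $\kappa_k^{E_*}$.

By \eqref{e:double} and the second bound,
\[ \EE X_\nu^+\le\EE X_0^++\EE\kappa_0/n_0+CQ_\nu\le2\EE X_1^++CQ_\nu . \]
The third bound follows from \eqref{e:short1}.

Finally, let $Y=\max(X([-n_k,n_k])-\delta_0/4,0)$, which has the law of $Y_{k+1}^+$. By \eqref{e:double},
\[ Y^2\le\tfrac14(Y_k^-+Y_k^+)^2+4\,\mathbf 1_{Y>0}\,\kappa_k/n_{k+1}. \]
Take expectations, and use $\kappa_k\le|\kappa_k-\kappa_0|+4n_0$ and \eqref{e:short1}:
\[ \frac{\sigma_k}4\le\EE(Y_k^+)^2-\EE(Y_{k+1}^+)^2+\frac{2\EE|\kappa_k-\kappa_0|}{n_k}+2^{3-k}\min(1,n_{k+1}\theta). \]
The last terms sum to at most $Cn_0\theta\ln\lambda$, and $\EE(Y_0^+)^2\le4n_0\theta$. This proves the fourth bound.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:B}]
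Fix a Lipschitz function $\varphi$ with values in $[0,1]$, equal to $1$ on $[\delta_0/2,18\delta]$ and to $0$ outside $[\delta_0/4,19\delta]$. Let $\varphi_i=\varphi(X([in_k,(i+1)n_k]))$. On the event defining $p_k$, either $\varphi_{-1}=1$, or $\varphi_0=1$, or $|Y_k^+-Y_k^-|\ge\delta$. Hence $p_k\le2\EE\varphi_0^2+C\sigma_k$.

Since $\varphi_0$ is a Lipschitz function of $Y_k^+$, stationarity gives
\[ \EE\varphi_0^2=\EE\varphi_0\varphi_{16}+\tfrac12\EE(\varphi_0-\varphi_{16})^2\le\EE\varphi_0\varphi_{16}+C\sigma_k . \]
Outside an event of probability $C\sigma_k$, the condition $\varphi_0>0$ forces $X\le20\delta$ on all sixteen blocks in $[0,16n_k]$. By Proposition~\ref{p:glue}, outside a further event of probability $Ce^{-cn_k}$ it forces $s([0,16n_k])\le20K^{16}\delta n_k\le n_k/K$. Proposition~\ref{p:bridge} and \eqref{e:lip} now give
\[ \EE\varphi_0^2\le\tfrac32(\EE\varphi_0)^2+C(\sigma_k+e^{-cn_k}). \]
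By the Cauchy--Schwarz and Markov inequalities,
\[ (\EE\varphi_0)^2\le\PP\{X_k^+\ge\delta_0/4\}\,\EE\varphi_0^2\le\tfrac13\EE\varphi_0^2 . \]
So the first term on the right can be absorbed.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:C}]
Fix $k\ge4$, and put $m=n_{k-4}$ and $\mathcal I=[-Wn_k,Wn_k]$. Call the blocks of level $k-4$ \emph{small}, and \emph{mark} the small blocks in $\mathcal I$ on which $X>\delta_0$. Let $\mathcal D$ be the smallest interval, possibly empty, that contains the marked blocks.

Apply Proposition~\ref{p:glue}, with $\ell=\delta_0m$, to all pairs of adjacent subintervals of $\mathcal I$ made of small blocks. Outside an event of probability $Ce^{-cn_k}$ we obtain:
\begin{enumerate}
\item[(a)] every subinterval of $\mathcal I$ made of unmarked small blocks has $s\le K^{32W}\delta_0m=\delta m$, and so is fast;
\item[(b)] $s(\mathcal I)\le K^2(2|\mathcal D|+m)$.
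\end{enumerate}
We claim that, outside a further event of probability $Cp_{k-4}^2$,
\begin{enumerate}
\item[(c)] $\mathcal D$ contains no fast block of level $k$.
\end{enumerate}

Suppose that $I\subset\mathcal D$ is such a block. Its small blocks have $X\le16\delta$. If the leftmost of them is marked, let $a$ be the left endpoint of $I$. Otherwise there is a marked block to the left of $I$; let $a$ be the right endpoint of the nearest one. Define $b$ symmetrically. The two small blocks meeting at $a$ satisfy $\min X\le16\delta$ and $\max X>\delta_0$, and so do the two meeting at $b$. The interval $[a,b]$ consists of $I$ and at most two unmarked runs. Thus $b-a\ge16m$ and $s([a,b])\le K^2\delta n_k\le(b-a)/K$. By Proposition~\ref{p:bridge} and \eqref{e:lip}, for given $a,b$ this has probability at most $\frac32p_{k-4}^2$. There are boundedly many choices of $a,b$, so the claim follows.

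Thus (a)--(c) hold outside an event of probability $\varepsilon_k\le C(p_{k-4}^2+e^{-cn_k})$. Let $w_k(j)$ be the probability that $j$ given consecutive blocks of level $k$ are slow. Then
\begin{equation}\label{e:flux}
w_{k+1}(5)\le w_k(6)+\varepsilon_k .
\end{equation}
Indeed, assume (a)--(c), and suppose that the five blocks of level $k+1$ in $[0,10n_k]$ are slow. By (a), the first and the last contain marked blocks. So $\mathcal D$ contains the middle three, and their six halves are slow by (c).

By stationarity, $d_k=w_k(5)-w_k(6)$ is the probability that a given block of level $k$ is fast and the next five are slow. It is also the probability of the reversed pattern. Summing \eqref{e:flux}, we get
\begin{equation}\label{e:ends}
\sum_{k=4}^jd_k\le w_4(5)+\sum_{k=4}^j\varepsilon_k .
\end{equation}

Now assume (a)--(c), and assume that neither pattern occurs in $\mathcal I$. If five consecutive blocks of level $k$ in $\mathcal I$ are slow, then all of them are. In that case the intervals \eqref{e:four} of level $k+r$ are slow, by \eqref{e:super}. Otherwise (c) gives $|\mathcal D|\le6n_k$, and (b) gives $s(\mathcal I)\le13K^2n_k\le\delta n_{k+r}$. In that case these four intervals are fast. Therefore
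\[ q_{k+r}\le4Wd_k+\varepsilon_k . \]
Sum over $4\le k\le\nu-r$ and use \eqref{e:ends}. The remaining quantities, $w_4(5)$ and $q_0,\dots,q_{r+3}$, are at most $Cn_0\theta$ by \eqref{e:short1}.
\end{proof}

\section{Theorems~\ref{t:1} and \ref{t:2}: proofs}

\begin{proof}[Proof of Theorem~\ref{t:1}]
Let $|E|\le2$ and $F_k=\EE\ln N(0,n_k)$. Then $F_{k+1}=2F_k-\EE\kappa_k^E\ln M$. Since $\sum_k1/n_{k+1}=1/n_0$, Proposition~\ref{p:msa} gives
\[ \gamma(E)=\frac{F_0}{n_0}-\ln M\sum_{k\ge0}\frac{\EE\kappa_k^E}{n_{k+1}}=\frac{F_1-F_0}{n_0}+O(\theta_1\ln M). \]
(Two-scale formulas of this type go back to \cite{GS}.) By \eqref{e:short2}, $F_1-F_0=n_0\gamma_0(E)+O(\theta_1)$. This proves \eqref{e:main} for $|E|\le2$. For $|E|>2$ it will follow from \eqref{e:out}.

Next let $E\in\mathbb C$ be at distance at least $2/\lambda$ from $[-1,1]$, so that all $|v_j|\ge2$. Lemma~\ref{l:wor}, read in both directions, shows that $D(0,n-1)$ has the largest modulus among the entries of $A_{n-1}\cdots A_0$. With $\gamma_0$ defined by its integral, we obtain
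\begin{equation}\label{e:zeta}
\gamma(E)-\gamma_0(E)=\lim_{n\to\infty}\frac1n\sum_{j<n}\EE\ln|\zeta_j|,\qquad\EE\frac1{v_{j-1}v_j}=\frac1{\lambda^2(E^2-1)}.
\end{equation}
For real $E$ we have $v_{j-1}v_j\ge4$ and $\zeta_j\in[1/2,1]$, whence $1\le-v_{j-1}v_j\ln\zeta_j\le4$ for $j\ge1$. This gives \eqref{e:out}.

It remains to prove \eqref{e:in}. By the Thouless formula \cite[Section~2]{SS}, $\gamma-\ln\lambda$ is the logarithmic potential of a probability measure on $\mathbb R$, and so is $\gamma_0-\ln\lambda$. Both are therefore harmonic in the upper half-plane and increasing in $\Im E$. Put $G=\lambda^2(\gamma-\gamma_0)$, and let $z=x+iy$ with $|x|\le1$ and $0<y\le1$. For $y\ge2/\lambda$, \eqref{e:zeta} gives
\[ G(z)=\Re\,(1-z^2)^{-1}+O(\lambda^{-2}y^{-4}),\qquad|G(z)|\le Cy^{-2}. \]
The last bound also holds for $y\le2/\lambda$, since there $|\gamma-\gamma_0|\le C$ by monotonicity and \eqref{e:main}.

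For a test function $\varphi$ on $(-1,1)$, let $U(y)=\int\varphi(x)G(x+iy)\,dx$. By harmonicity, $U^{(4)}=\int\varphi^{(4)}G\,dx$. So $U$ and $U^{(4)}$ are $O_\varphi(y^{-2})$, and three integrations show that $U'$ is bounded on $(0,1]$, uniformly in $\lambda$. Also $U$ is continuous at $0$, by monotone convergence. Hence
\[ U(0)=U(\lambda^{-1/3})+o(1)\longrightarrow\int\frac{\varphi(x)\,dx}{1-x^2}. \qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:2}]
Take $E=E_*$, and let
\[ \Omega=\{\omega:\gamma(E_*;\omega)>(1-1/K)\ln M\}. \]
For almost every $\omega\notin\Omega$, the interval $[0,n_k]$ is slow for all large $k$. So $\PP(\Omega^c)\le C\theta_1$ by Proposition~\ref{p:msa}.

Let $B\subset\Omega$ be invariant under $T^p$, where $p\ge1$. Choose a continuous $f$ with $0\le f\le1$ and $\EE|f-\mathbf 1_B|\le\epsilon$. Apply Proposition~\ref{p:bridge} with $g=f$, and let $L\to\infty$ through multiples of $p$. We get $\PP(B)-2\epsilon\le\frac32(\PP(B)+\epsilon)^2$. Hence $\PP(B)=0$ or $\PP(B)\ge2/3$. The same holds for $\Omega\setminus B$, so $T^p$ is ergodic on $\Omega$.

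By Pesin's theorem \cite{P}, an ergodic component of positive area with nonzero exponents splits into finitely many cyclically permuted sets, on which the return map is Bernoulli. Since all powers of $T$ are ergodic on $\Omega$, there is only one such set. Finally, $\gamma(E_*;\omega)$ is almost everywhere constant on $\Omega$, and this constant differs from $\gamma(E_*)$ by at most $\PP(\Omega^c)\ln M$.
\end{proof}

\section{Proposition~\ref{p:short}: proof}\label{s:short}

Put $\alpha=\epsilon/10$ and $\Lambda=(\ln\lambda)^{6/\alpha}$. Let $u(x)=2+\lambda\cos x$, so that $u_j=u(x_j)$ is $v_j$ at the energy $E_*$.

The set $\{x:|\cos x+E|\le t\}$ has measure at most $C\min(t^{1/2},t|E^2-1|^{-1/2})$. By independence, $\EE\min(1,|v_0v_1|^{-1})\le(\EE|v_0|^{-p})^2$ for $0<p<1$. Taking $p=\frac12-\frac1{\ln\lambda}$ and $p=1-\frac1{\ln\lambda}$, we find
\begin{equation}\label{e:two}
\EE\min(1,|v_0v_1|^{-1})\le\vartheta:=\frac{C\ln^2\lambda}{\lambda+\lambda^2|E^2-1|}.
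\end{equation}
The bound for $u_0u_1$ is $C\lambda^{-2}\ln^2\lambda\le C\vartheta$. Hence the event
\[ \mathcal W=\{|v_{j-1}v_j|\ge\Lambda\text{ and }|u_{j-1}u_j|\ge\Lambda\text{ for }0<j<n\} \]
satisfies $\PP(\mathcal W^c)\le Cn\Lambda\vartheta$. Choose $C_\epsilon$ so that $\theta\ge\Lambda\vartheta\ln\lambda$.

\paragraph{Proof of \eqref{e:short2}.}
On $\mathcal W$, Lemma~\ref{l:wor} applies to all four entries of $A_{n-1}\cdots A_0$. It gives $N=N(0,n)\ge2^{-n}\Lambda^{n/2}\ge e^n$. The squares of the entries add up to $N^2+N^{-2}$, so
\[ \ln N=\sum_{j=1}^{n-2}\ln|v_j|+\tfrac12\ln\big[(1+v_0^2)(1+v_{n-1}^2)\big]+O\Big(e^{-n}+\sum_{j=1}^{n-1}\frac1{|v_{j-1}v_j|}\Big). \]
By \eqref{e:two}, the integral of the error over $\mathcal W$ is $O(n\vartheta)$. On $\mathcal W^c$, both $\ln N$ and the main term are $O(n\ln\lambda)$, apart from summands with $|v_j|<\lambda^{-10}$. These summands have total mean $O(n\lambda^{-4})$. Taking expectations gives \eqref{e:short2}.

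\paragraph{Proof of \eqref{e:short1}.}
Call $x$ \emph{resonant} if $|u(x)|$ or $\lambda|\cos x+E|$ is at most $\lambda^{1-\alpha}$. The resonant set has measure at most $C\lambda^{-\alpha/2}\le1/\Lambda$. Let $R$ be the number of resonant points among $x_0,\dots,x_{n-1}$. On $\mathcal W$ we have $|u_j|,|v_j|\ge1/M$, so Lemma~\ref{l:wor} gives $s([0,n])\le3\alpha n+4R$. It therefore suffices to prove
\begin{equation}\label{e:ld}
\PP(\mathcal W\cap\{R\ge\alpha n\})\le e^{-n}.
\end{equation}

Divide $\{|u|\ge1/M\}$ into at most $C\ln\lambda$ arcs. We arrange that each arc is wholly resonant or wholly nonresonant, and that $|u|$ varies on it by a factor at most $2$. Fix a sequence of arcs $I_0,\dots,I_{n-1}$ visited by some orbit in the event \eqref{e:ld}, and let $U_j=\inf_{I_j}|u|$. Then $U_jU_{j+1}\ge\Lambda/4$.

Fix $x_{-1}$, and let $x_0$ range over $I_0$. Then $dx_{j+1}/dx_0=D(0,j)$ at the energy $E_*$. As long as the orbit follows the arcs up to time $j$, Lemma~\ref{l:wor} gives
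\[ U_j/2\le|dx_{j+1}/dx_j|\le3U_j . \]
A \emph{piece of generation $j$} is a nonempty set of $x_0$ for which the lifted points $x_1,\dots,x_j$ lie in prescribed lifts of $I_1,\dots,I_j$. By induction, each piece is an interval. Let $l_j$ be the greatest length of the $x_j$-image of a piece of generation $j$. Then $l_j\le|I_j|$ and $l_{j+1}\le3U_jl_j$, and each piece contains at most $2+3U_jl_j$ pieces of the next generation. A piece of the last generation has length at most $l_{n-1}\prod_{j<n-1}(2/U_j)$. So the total length of the last generation is at most
\[ C^n\prod_{j<n}f_j,\qquad f_j=l_j+1/U_j\quad(j<n-1),\qquad f_{n-1}=l_{n-1}. \]

If $U_j\ge\Lambda^{1/3}$ or $j=n-1$, then $f_j\le7$, and $f_j\le2\Lambda^{-1/3}$ when $I_j$ is resonant. In the remaining case $I_j$ is resonant, $U_{j+1}\ge\Lambda^{1/3}$, and
\[ f_jf_{j+1}\le\frac2{U_j}\Big(3U_jl_j+\frac1{U_{j+1}}\Big)\le\frac C\Lambda . \]
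These pairs $\{j,j+1\}$ are disjoint, so $\prod f_j\le C^n\Lambda^{-\alpha n/3}=C^n(\ln\lambda)^{-2n}$. Summing over at most $(C\ln\lambda)^n$ sequences of arcs and integrating in $x_{-1}$ proves \eqref{e:ld}. \qed

\section{Propositions~\ref{p:glue} and \ref{p:bridge}: proofs}\label{s:dyn}

\subsection{Regular times}

Let $\psi$ be a nonzero solution on $[0,n]$. The sequence $\Delta_i=i-\log_M(\|\bp_i\|/\|\bp_0\|)$ is nondecreasing. We call $\Delta_n$ the \emph{loss} of $\psi$. A time $j$ is \emph{regular} for $\psi$ if
\[ |\Delta_i-\Delta_j|\le|i-j|/100\qquad(0\le i\le n). \]
At most $200\Delta_n$ times are not regular; this is Pliss's lemma \cite{Pl}. To see it, take the largest $j$ for which the inequality fails with some $i<j$, remove $(i,j]$, and repeat to the left. The removed intervals have total length at most $100\Delta_n$. Failures with $i>j$ are counted in the same way. At a regular time $0<j<n$,
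\begin{equation}\label{e:reg}
|\psi_{j-1}/\psi_j|\le2M^{-0.99},\qquad|\psi_j/\psi_{j+1}|\le2M^{-0.99},\qquad|v_j|\ge M^{0.99}/3 .
\end{equation}

Let $\Xi=\{(1,p):p=1,\dots,100\}$. For any real $2\times2$ matrix $B$, all but at most one of the $\xi\in\Xi$ satisfy $\|B\xi\|\ge c\|B\|\|\xi\|$. We call these \emph{good for $B$}.

We shall move the initial point along a line $\omega+t\xi$, $\xi\in\mathbb R^2\setminus\{0\}$, and use lifted orbits. The $x_i(t)$ are entire functions of $t$. The sequence $a_i=dx_i/dt$ is the solution at the energy $E_*$ with $\ba_0=\xi$. Let $\psi(t)$ be a solution at the energy $E$ whose real initial vector $\bp_0$ does not depend on $t$. The choice $E=E_*$, $\psi=a$ is allowed.

\begin{lemma}\label{l:dist}
Suppose that $j$ is regular for $a(0)$ and $\psi(0)$. For $0\le k\le j$ and complex $t$ with $|t|\le M^{3(j-k+1)/4}/\|\ba_j(0)\|$,
\[ \|\bp_k(t)-\bp_k(0)\|\le M^{-1/5}\|\bp_k(0)\|, \]
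and the same holds for $\ba_k$.
\end{lemma}
\begin{proof}
We use induction on $k$; the case $k=0$ is trivial. For $0\le i<k$, the induction hypothesis and regularity give
\[ |x_i(t)-x_i(0)|\le2|t|\,\|\ba_i(0)\|\le2M^{-0.24(j-i)} . \]
Now write
\[ \bp_k(t)-\bp_k(0)=\sum_{i<k}A_{k-1}(t)\cdots A_{i+1}(t)\,(A_i(t)-A_i(0))\,\bp_i(0). \]
Since $M^{k-i}\|\bp_i(0)\|=M^{\Delta_k-\Delta_i}\|\bp_k(0)\|\le M^{0.01(j-i)}\|\bp_k(0)\|$, the sum has norm at most $2\sum_{m\ge1}M^{-0.23m}\|\bp_k(0)\|$. The proof for $\ba_k$ is the same.
\end{proof}

\subsection{Proof of Proposition~\ref{p:bridge}}

Let $F$ be the integrand on the left, including the indicator. We make four choices, each by averaging, and discard a small part of $\int F$ at each step.

Choose $\xi\in\Xi$ that is good for $DT^L(\omega)$, and $\xi'\in\Xi$ that is good for its inverse. Each choice discards at most $1\%$. Let $a$ and $b$ be the solutions at $E_*$ with $\ba_0=\xi$ and $\bb_L=\xi'$. The losses of $a$, and of $b$ read backwards, are at most $2L/K$. So all but $800L/K$ times are regular for both. Choose $j\in[L/4,3L/4]$ that is regular for both, discarding at most $2\%$. Finally, choose $z\in\mathbb T$ at distance at least $1/100$ from $x_{j-1}$ and $x_j$, discarding at most $1\%$. The remaining set $Z$ carries at least $95\%$ of $\int F$.

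Let $\Gamma$ be the closed line through $\omega$ in the direction $\xi=(1,p)$. Label it by $x_0-px_{-1}\in\mathbb T$, so that the area element is $d\omega=dt\,d\Gamma$. Likewise, let $\Gamma'$ be the line through $T^L\omega$ in the direction $\xi'$. Since $T$ preserves area, the map $\omega\mapsto(\Gamma,\Gamma')$ has Jacobian $|[a,b]|$. On $Z$, \eqref{e:reg} gives
\[ |[a,b]|=(1+o(1))\|\ba_j\|\|\bb_j\|\qquad(\lambda\to\infty). \]

For $\omega\in Z$, let $I$ be the component of $\Gamma\setminus\{x_j=z\}$ containing $\omega$. By Lemma~\ref{l:dist}, its $t$-length is $(2\pi+o(1))/\|\ba_j\|$, so its diameter is less than $M^{-L/5}$. The same lemma shows that $T^jI$ is a graph of $x_{j-1}$ over $x_j$, with slope $o(1)$, crossing the square $(z,z+2\pi)^2$. Define $I'\subset\Gamma'$ in the same way, using the condition $x_{j-1}=z$. Then $T^{j-L}I'$ is a graph of $x_j$ over $x_{j-1}$, with slope $o(1)$, in the same square. Two such graphs meet only once, so $(I,I')$ determines $\omega$.

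For fixed $\Gamma,\Gamma'$, distinct components are disjoint. Hence
\[ \sum_{\omega\in Z\cap\Gamma\cap T^{-L}\Gamma'}\frac{F(\omega)}{|[a,b]|}\le\frac{1+o(1)}{4\pi^2}\int_\Gamma f^+dt\int_{\Gamma'}g^+dt . \]
Integrating over $\Gamma,\Gamma'$ and using the area formula, we get $\EE[F;Z]\le(1+o(1))\EE f^+\EE g^+$. \qed

\subsection{Two local lemmas}

Keep the notation of Lemma~\ref{l:dist}. Let $\chi(t)$ be a second solution, with fixed real initial vector and $[\psi,\chi]=1$. Using the bilinear scalar product, put $R_i=\langle\bc_i,\bp_i\rangle/\langle\bp_i,\bp_i\rangle$. With $\bp_i^\perp=(-\psi_i,\psi_{i-1})$, we have
\begin{equation}\label{e:R}
\bc_i=R_i\bp_i+\frac{\bp_i^\perp}{\langle\bp_i,\bp_i\rangle},\qquad
R_{i+1}-R_i=\frac{\langle A_i\bp_i^\perp,\bp_{i+1}\rangle}{\langle\bp_i,\bp_i\rangle\langle\bp_{i+1},\bp_{i+1}\rangle}.
\end{equation}

\begin{lemma}\label{l:local}
Let $0<j<n$ be regular for $a(0)$ and $\psi(0)$, and put $y=a_j(0)t$. There is a real polynomial $P$ of degree less than $20$ with the following property. If $t$ is real and $j$ is regular for $\psi(t)$, then $V=\lambda\psi_j(0)^2R_n(t)-P(y)$ satisfies
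\begin{align*}
|V|&\le M^{1/4}&&\text{if }|y|\le2M^{1/2},\\
\Big|V-\frac1{\cos(x_j(0)+y)+E}\Big|&\le M^{-2/3}&&\text{if }|y|\le1 .
\end{align*}
\end{lemma}
\begin{proof}
By \eqref{e:R},
\[ \frac{\chi_j}{\psi_j}=R_0+\sum_{k=1}^j(R_k-R_{k-1})+\frac{\psi_{j-1}}{\psi_j\langle\bp_j,\bp_j\rangle}. \]
Here $R_0$ is constant. Include the last term in the summand $k=j$, multiply by $\lambda\psi_j(0)^2$, and put $m=j-k+1$. We have $\|\bp_i(0)\|\ge M^{i-j}\|\bp_j(0)\|$ for $i\le j$. So, by Lemma~\ref{l:dist} and \eqref{e:R}, the $k$th summand is holomorphic and bounded by $CM^{2m+1}$ on $|y|\le\frac12M^{3m/4}$. On $|y|\le2M^{1/2}$ it differs from its Taylor polynomial of degree $19$ by at most $CM^{2m+1-5m}$. Summing over $k$, we obtain
\[ \lambda\psi_j(0)^2\chi_j(t)/\psi_j(t)=P(y)+O(M^{-2}). \]

Now let $j$ be regular for $\psi(t)$, and evaluate at $t$. By \eqref{e:R} and regularity, both $R_n-R_{j+1}$ and $R_{j+1}-\chi_{j+1}/\psi_{j+1}$ are $O(M^{-1.97}\psi_j^{-2})$. By \eqref{e:reg},
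\[ \frac{\chi_{j+1}}{\psi_{j+1}}-\frac{\chi_j}{\psi_j}=\frac1{\psi_j^2(v_j-\psi_{j-1}/\psi_j)}=\frac1{\psi_j^2}\Big(\frac1{v_j}+O(M^{-2})\Big). \]
Therefore
\[ V=\frac{\psi_j(0)^2}{\psi_j(t)^2}\cdot\frac1{\cos x_j(t)+E}+O(M^{-0.97}),\qquad|\cos x_j(t)+E|\ge M^{-0.01}. \]
This and Lemma~\ref{l:dist} give the first bound. For $|y|\le1$, Lemma~\ref{l:dist} and Cauchy's estimates give $\psi_j(t)/\psi_j(0)=1+O(M^{-3/4})$ and $x_j(t)=x_j(0)+y+O(M^{-3/4})$. The resulting error in $V$ is $O(M^{-0.73})$, which gives the second bound.
\end{proof}

Call a real triple $(b,\tilde b,\rho)$, $\rho\ne0$, \emph{$\epsilon$-matched} if
\[ \big|\ln|\rho|\big|\le\epsilon\qquad\text{and}\qquad\operatorname{dist}\big(\tilde b\operatorname{sgn}\rho-b,\ \pi+2\pi\mathbb Z\big)\le\epsilon . \]

\begin{lemma}\label{l:sub}
For every $\epsilon>0$ there is $\tau>0$ with the following property. Let $|E|\le2$, $0<|\rho|\le1$, $w\ge0$, and let $P$ be a real polynomial of degree less than $20$. Suppose that $w=0$ or that $(b,\tilde b,\rho)$ is not $\epsilon$-matched. Then the $\tau$-neighbourhood of
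\[ \Big\{y\in[-1,1]:\ \Big|\frac1{\cos(b+y)+E}+\frac w{\cos(\tilde b+\rho y)+E}-P(y)\Big|\le\tau\Big\} \]
has measure at most $\epsilon$.
\end{lemma}
\begin{proof}
Take counterexamples with $\tau\to0$. Passing to a subsequence, assume that $E$, $\rho$, and $b,\tilde b$ modulo $2\pi$ converge, and that the closures of the sets converge in the Hausdorff metric. The limit set has measure at least $\epsilon$, so a meromorphic identity on it holds everywhere.

\medskip\noindent{\bf Case 1:} the limit of $\rho$ is not zero. Normalize the vector $(1,w,P)$ and pass to a limit $(w_1,w_2,P_\infty)\ne0$. Then $w_1,w_2\ge0$ and
\[ \frac{w_1}{\cos(b+y)+E}+\frac{w_2}{\cos(\tilde b+\rho y)+E}\equiv P_\infty(y). \]
Letting $y\to i\infty$ gives $P_\infty=0$. Clearing denominators, we find that $w_1=w_2>0$ and $\cos(\tilde b+\rho y)\equiv-\cos(b+y)$. So, far along the sequence, $w>0$ and the triple is $\epsilon$-matched. This is a contradiction.

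\medskip\noindent{\bf Case 2:} $\rho\to0$. Write $\cos(\tilde b+\rho y)+E=\nu F(y)$, where $F$ has supremum norm $1$ on $[-1,1]$, and put $G=PF-w/\nu$. On our set,
\[ |F/(\cos(b+y)+E)-G|\le\tau . \]
Both $F$ and $G$ are annihilated by $\partial^{20}(\partial^2+\rho^2)^{20}$. As $\rho\to0$, bounded sequences of such functions have subsequences that converge uniformly to polynomials. Divide by $1+\|G\|$ and pass to a limit. We get polynomials $F_\infty\ne0$ and $G_\infty$ with
\[ w_1F_\infty\equiv(\cos(b+y)+E)\,G_\infty,\qquad w_1+\|G_\infty\|=1 . \]
The identity forces $G_\infty=0$ and then $w_1=0$, again a contradiction.
\end{proof}

\subsection{Proof of Proposition~\ref{p:glue}}

By stationarity we may take the two intervals to be $[-\tilde n,0]$ and $[0,n]$. Round the maximum in the statement up to an integer, and sum over its possible values. It then suffices to show, for each integer $\ell\ge1$, that the event
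\begin{equation}\label{e:bad}
s([-\tilde n,0])\le\ell,\qquad s([0,n])\le\ell,\qquad s_E([-\tilde n,n])\ge25000\,\ell
\end{equation}
has probability at most $e^{-\ell}/2$, and likewise with $E_*$ in the last condition. The two proofs are identical. By \eqref{e:super} we may assume that $n,\tilde n>J:=6000\,\ell$.

\paragraph{Reduction to a line.}
Choose $\xi\in\Xi$ good for both $DT^n$ and $DT^{-\tilde n}$. Choose a unit vector $\bp_0$, parallel to an element of $\Xi$, that is good for the two corresponding matrices at the energy $E$. There are $10^4$ possible choices. Fix one of them, and fix a line $\omega+t\xi$, $0\le t<2\pi$. Let $Z$ be the set of $t$ at which \eqref{e:bad} holds and this choice is good.

Define the reflected solutions $\tilde a_i=a_{-1-i}$, $\tilde\psi_i=\psi_{-1-i}$ and $\tilde\chi_i=-\chi_{-1-i}$ on $[0,\tilde n]$. Then $[\tilde\psi,\tilde\chi]=1$ and $\tilde R_{\tilde n}=-R_{-\tilde n}$. On $Z$, each of $a,\psi,\tilde a,\tilde\psi$ has loss at most $2\ell$. By \eqref{e:R}, the solution $\chi-R_i\psi$ has norm $1/\|\bp_i\|$ at time $i$. Apply \eqref{e:wr} to these solutions with $i=n$ and $i=-\tilde n$. On $Z$ we get
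\begin{equation}\label{e:cancel}
|R_n+\tilde R_{\tilde n}|\le\frac{N(-\tilde n,n)}{\|\bp_n\|\,\|\bp_{-\tilde n}\|}\le M^{-4J}.
\end{equation}

\paragraph{Pairs of times.}
Let $\epsilon_1>0$ be a small absolute constant, and let $\epsilon\in(0,\epsilon_1)$ be much smaller. Both are fixed below. A \emph{pair at $t$} is a couple $(j,k)$ with $1\le j,k\le J$ such that $j$ is regular for $a$ and $\psi$, $k$ is regular for $\tilde a$ and $\tilde\psi$, and
\[ \rho=\tilde a_k/a_j\quad\text{satisfies}\quad|\rho|^{\pm1}\le2M^{1/2}. \]
The pair is \emph{matched} if $(x_j,\tilde x_k,\rho)$ is $\epsilon$-matched. It is of the \emph{first kind} if it is not matched. It is of the \emph{second kind} if it is matched and $(j+1,k+1)$ is also a matched pair.

\medskip\noindent{\bf Claim.} {\em Fix $(j,k)$ and a kind, and let $S$ be the set of $t\in Z$ at which $(j,k)$ is a pair of that kind. For each $t_0\in S$ there is $d\in\{|a_j(t_0)|^{-1},|\tilde a_k(t_0)|^{-1}\}$ such that the $dM^{-2}$-neighbourhood of $S\cap[t_0-d,t_0+d]$ has measure at most $\epsilon_1d$.}

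\medskip
We first deduce the proposition from the claim. Let $t\in Z$. For $1\le m\le5000\,\ell$, let $j(m)$ and $k(m)$ be the first times at which $\|\ba_j\|\ge M^m$ and $\|\tilde\ba_k\|\ge M^m$, respectively. These norms are then less than $M^{m+1}$. Both times increase strictly with $m$ and are at most $m+2\ell$.

Each of our four solutions has at most $400\ell$ irregular times. So, for all but $4800\,\ell$ values of $m$, the times $j(m),j(m)+1,j(m)+2$ are regular for $a,\psi$, and the times $k(m),k(m)+1,k(m)+2$ are regular for $\tilde a,\tilde\psi$. Take such an $m$. If the two norms differ by a factor greater than $M^{1/2}$, advance the time of the smaller one by a step. The result is a pair $(j,k)$. If it is matched, then $(j+1,k+1)$ is a pair too. In every case we obtain a pair of the first or second kind with
\begin{equation}\label{e:scale}
M^m/2\le|a_j|,|\tilde a_k|\le M^{m+3}.
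\end{equation}

Select $\ell$ such values of $m$, at mutual distances at least $10$. The associated $j$ and $k$ increase strictly with $m$. The list of the triples $(m,j,k)$ and their kinds is therefore determined by three subsets of $\{1,\dots,J\}$ and $\ell$ binary choices. There are at most $2^{3J+\ell}$ lists. Fix one, and let $Z'$ be the set of $t\in Z$ that give it.

Let $m$ occur in the list, and let $B$ be an $M$-adic interval of length $M^{-m}$. By \eqref{e:scale}, at points of $Z'$ the radii in the claim lie in $[M^{-m-3},2M^{-m}]$. By Vitali's lemma, $Z'\cap B$ is covered by intervals from the claim with $\sum d\le5|B|$. Hence $Z'$ meets at most a fraction $5\epsilon_1$ of the $M$-adic subintervals of $B$ of length $M^{-m-5}$. Iterating over the $\ell$ values of $m$, we see that $Z'$ has measure at most $C(5\epsilon_1)^\ell$. By Fubini's theorem, \eqref{e:bad} has probability at most
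\[ C\,(2^{18001}\cdot5\epsilon_1)^\ell . \]
We fix $\epsilon_1$ so that this is at most $e^{-\ell}/2$ for all $\ell\ge1$.

\paragraph{Proof of the claim: second kind.}
This step fixes $\epsilon$. Put $y=a_j(t_0)(t-t_0)$ and $d=|a_j(t_0)|^{-1}$; primes will denote derivatives in $y$. If no choice of $\epsilon$ worked for all large $\lambda$, there would be counterexamples with $\epsilon\to0$ and $\lambda\to\infty$.

Let $\sigma=\operatorname{sgn}\rho(t_0)$ and $f(y)=x_j$. Let $g(y)$ be $\sigma\tilde x_k$ plus the odd multiple of $\pi$ for which $|g(0)-f(0)|\le\epsilon$. Then $f'(0)=1$ and $g'(0)=|\rho(t_0)|\to1$. By Lemma~\ref{l:dist}, $f'$ and $g'$ are bounded on $|y|\le M^{3/4}/3$. So on $[-1,1]$
\[ f'',g''=O(M^{-3/4}),\qquad f''',g'''=O(M^{-3/2}). \]
Thus $h=g-f$ tends to zero in $C^2[-1,1]$, and $\lambda h'''\to0$. The derivatives of $x_{j-1}$ and $\tilde x_{k-1}$ also tend to zero. For $\Theta=x_{j+1}+\sigma\tilde x_{k+1}$, the recurrence of the map gives
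\begin{align*}
\Theta'&=(2+\lambda\cos f)f'+(2-\lambda\cos g)g'+o(1)\\
&=4-\lambda(h\cos f)'+O(\lambda\|h\|_{C^2}^2)+o(1).
\end{align*}

Put $L=1+\lambda\|h\|_{C^2}\le M$. Along a subsequence, $f(0)\to b$ modulo $2\pi$, $1/L\to w$, and $\lambda h/L$ tends in $C^2$ to a polynomial $P$, where $w+\|P\|_{C^2}=1$. Then, uniformly on $[-1,1]$,
\[ \Theta'/L\longrightarrow4w-(P(y)\cos(b+y))' . \]
The limit is not identically zero, since $P(y)\cos(b+y)$ is affine only if $P=0$. This is where the term $2x_0$ in the definition of $T$ is used.

Remove open neighbourhoods, of total length $\epsilon_1/2$, of the finitely many zeros of this limit and of $\cos(b+y)$. On each remaining interval, $\Theta$ is monotone and $|\Theta'|\asymp L$, with constants that do not change along the subsequence. There $\tilde a_{k+1}/a_{j+1}$ has sign $-\sigma$, because $\cos\tilde x_k=-\cos g$. So, if $(j+1,k+1)$ is matched, $\Theta$ lies within $\epsilon$ of $\pi+2\pi\mathbb Z$. This confines $y$ to $O(L)$ intervals of length $O(\epsilon/L)$. Their $M^{-2}$-neighbourhood has measure $O(\epsilon+1/M)\to0$, a contradiction.

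\paragraph{Proof of the claim: first kind.}
The two sides play symmetric roles, so assume that $|\rho|\le1$, where $\rho=\rho(t_0)$. Put
\[ b=x_j(t_0),\quad\tilde b=\tilde x_k(t_0),\quad w=\psi_j(t_0)^2/\tilde\psi_k(t_0)^2,\quad y=a_j(t_0)(t-t_0). \]
Apply Lemma~\ref{l:local} on both sides, with base point $t_0$. The variable on the reflected side is $\tilde y=\rho y$.

Suppose first that $w\le M^{1/2}$. Multiply \eqref{e:cancel} by $\lambda\psi_j(t_0)^2\le M^{2J+1}$. For $t\in S$ with $|y|\le1$ we obtain
\[ \Big|\frac1{\cos(b+y)+E}+\frac w{\cos(\tilde b+\rho y)+E}-P(y)\Big|\le CM^{-1/6}, \]
with a single polynomial $P$ of degree less than $20$.

If $w>M^{1/2}$, multiply \eqref{e:cancel} by $\lambda\tilde\psi_k(t_0)^2$ instead. For $t\in S$ with $|\tilde y|\le1$ we have $|y|\le2M^{1/2}$. So the first bound of Lemma~\ref{l:local} applies on the unreflected side, and
\[ \Big|\frac1{\cos(\tilde b+\tilde y)+E}-P(\tilde y)\Big|\le CM^{-1/4} \]
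with another such polynomial.

In both cases Lemma~\ref{l:sub} gives the claim, once $\lambda$ is large enough in terms of $\epsilon$. This completes the proof of Proposition~\ref{p:glue}. \qed

\begin{thebibliography}{99}

\bibitem{BXY} A.~Blumenthal, J.~Xue, L.-S.~Young, Lyapunov exponents for random perturbations of some area-preserving maps including the standard map, Ann.\ of Math.\ 185 (2017), 285--310.

\bibitem{B} J.~Bourgain, On the Lyapounov exponents of Schr\"odinger operators associated with the standard map, arXiv:1202.6399.

\bibitem{Ch} B.~V.~Chirikov, A universal instability of many-dimensional oscillator systems, Phys.\ Rep.\ 52 (1979), 263--379.

\bibitem{D} P.~Duarte, Plenty of elliptic islands for the standard family of area preserving maps, Ann.\ Inst.\ H.~Poincar\'e Anal.\ Non Lin\'eaire 11 (1994), 359--409.

\bibitem{GS} M.~Goldstein, W.~Schlag, H\"older continuity of the integrated density of states for quasi-periodic Schr\"odinger equations and averages of shifts of subharmonic functions, Ann.\ of Math.\ 154 (2001), 155--203.

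\bibitem{NS} B.~Nica, J.~\v{S}pakula, Strong hyperbolicity, Groups Geom.\ Dyn.\ 10 (2016), 951--964.

\bibitem{O} OpenAI, Positive metric entropy for the standard map at large parameters, preprint, 23 September 2026, \url{https://github.com/openai/math}.

\bibitem{P} Ya.~B.~Pesin, Characteristic Lyapunov exponents and smooth ergodic theory, Russian Math.\ Surveys 32:4 (1977), 55--114.

\bibitem{Pl} V.~A.~Pliss, On a conjecture of Smale, Differ.\ Uravn.\ 8 (1972), 268--282.

\bibitem{SS} M.~Shamis, T.~Spencer, Bounds on the Lyapunov exponent via crude estimates on the density of states, arXiv:1407.6433.

\bibitem{Sl} S.~Slijep\v{c}evi\'c, Positivity of metric entropy of the standard map at large parameters, arXiv:2611.09361.

\bibitem{Sp} T.~Spencer, Ergodic Schr\"odinger operators, in: Analysis, et cetera, Academic Press, 1990, 623--637.

\bibitem{TL} S.~Tomsovic, A.~Lakshminarayan, Fluctuations of finite-time stability exponents in the standard map and the detection of small islands, arXiv:0706.1494.

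\end{thebibliography}

\end{document}
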